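\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\bK}{\mathbf K}
\newcommand{\oK}{\overline{\mathbf K}}
\newcommand{\bW}{\mathbf W}
\newcommand{\pa}{\partial}
\newcommand{\wg}{\wedge}
\newcommand{\ot}{\otimes}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coLie}{coLie}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\spc}{sp}
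\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\hocolim}{hocolim}

\begin{document}

\title{The Relations among Polylogarithmic Cycles\\
in Bloch's Higher Chow Groups $CH^m(F,2m-1)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} Zhao proved the non-degenerate 22-term relations
for the Bloch--Kriz--Totaro cycles of weight three. We treat every weight
and every field, and we prove a converse. Any linear relation among
classical polylogarithms that comes from rational functional equations of
multiple polylogarithms holds for these cycles, modulo boundaries and
decomposable cycles. Any relation that holds modulo boundaries and cycles
with a factor of codimension one comes from such functional equations.
Both statements are unconditional. Under the Beilinson--Soul\'e vanishing
conjecture they determine the relations exactly, and the resulting Bloch
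group embeds in $CH^m(F,2m-1)_\Q$ for all $m$.

\section{Introduction}

All groups in this paper are tensored with $\Q$. Goncharov \cite{Go}
conjectured that the motivic cohomology of a field $F$ in weight $m$ is
computed by a complex
$$\mathcal G_m(F)\to\mathcal G_{m-1}(F)\ot F^\times\to\cdots\to
\textstyle\bigwedge^mF^\times ,$$
where $\mathcal G_m(F)$ is $\Q[\PP^1_F]$ modulo specializations of
functional equations of the $m$-th polylogarithm. In degree one the
comparison with $CH^m(F,2m-1)$ should be given by the cycles of Totaro
\cite{T} and Bloch--Kriz \cite{BK},
$$\rho_m\{a\}=C_a^{(m)}=\Bigl[x_1,\dots,x_{m-1},1-x_1,1-\frac{x_2}{x_1},
\dots,1-\frac{a}{x_{m-1}}\Bigr],\qquad \rho_m\{0\}=\rho_m\{\infty\}=0.$$
This requires that the cycles satisfy the functional equations, and that
they satisfy no other relations.

Gangl and M\"uller-Stach \cite{GM} proved the five-term relation for $m=2$
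and the inversion and Kummer--Spence relations for $m=3$, modulo boundaries
and certain products of cycles. Zhao \cite{Zh} proved the 22-term relation
for non-degenerate arguments, with $\{1\}$ replaced by
$\eta=\{a\}+\{1-a\}+\{1-a^{-1}\}$. He left the relation $\eta=\{1\}$ open.

For general $m$, Beilinson--Deligne \cite{BD} and de Jeu \cite{dJ}
construct classes in $K$-theory, for number fields or under vanishing
conjectures. Kimura \cite{Ki} studies the problem of mapping
$\mathcal G_m(F)$ to the Lie coalgebra of \cite{BK}, also under a vanishing
hypothesis. Bolbachan proves the comparison in degree $m-1$ \cite{Bo1} and
studies functional equations in an analogue of Bloch's complex \cite{Bo2}.
On the completeness of the relations, the strongest results we know are
those of Kupers, Rudenko and Sierra. They describe the indecomposable part
of $K_5^{(3)}(F)$ by Goncharov's complex for all fields \cite{KRS1}, and
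they find all relations among motivic multiple polylogarithms over number
fields \cite{KRS2}.

We allow both the weight and the field to be arbitrary. Let $k$ be an
algebraic closure of $F$. Let $\cL_m(k)$ be the space of formal multiple
polylogarithms of weight $m$ modulo specializations of rational functional
equations, as defined in \cite{CMRR} and recalled in \S\ref{setup}. Put
$$\cR_m(F)=\ker\bigl(\Q[\PP^1_F]\to\cL_m(k),\ \{a\}\mapsto\Li_m(a)\bigr).$$
Its definition involves neither cycles nor $K$-theory. We call a cycle
\emph{decomposable} if it is a combination of products of two cycles of
positive codimension, and \emph{negligible} if in each product one factor
has codimension one. For $m\le3$ the two notions agree. We write
$\mathrm{BS}(w)$ for the Beilinson--Soul\'e vanishing statement that
$CH^r(k,n)=0$ whenever $1\le r\le w$ and $n\ge2r$. It is true for $w\le1$.

\begin{thm}\label{main}
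Let $F$ be any field, $m\ge2$ and $\xi\in\Q[\PP^1_F]$. Consider the
statements:
\begin{itemize}
\item[(a)] over $k$, $\rho_m(\xi)$ is a boundary plus a negligible cycle;
\item[(b)] $\xi\in\cR_m(F)$;
\item[(c)] over $k$, $\rho_m(\xi)$ is a boundary plus a decomposable cycle.
\end{itemize}
Then {\rm(a)} implies {\rm(b)}, and {\rm(b)} implies {\rm(c)}. If
$\mathrm{BS}(m-2)$ holds, all three are equivalent.
\end{thm}

In particular, with no hypothesis, a higher Chow cycle of the form
$\rho_m(\xi)+(\text{negligible})$ with $\xi\notin\cR_m(F)$ is nonzero in
$CH^m(F,2m-1)$. In weight three we also remove Zhao's non-degeneracy
condition and prove $\eta=\{1\}$, over $F$ itself (Corollary~\ref{wt3}).

Let $B_m(F)\subset\Q[\PP^1_F]/\cR_m(F)$ be the kernel of Goncharov's
differential, which is $\{a\}\mapsto\{a\}\ot a$ for $m\ge3$ and
$\{a\}\mapsto(1-a)\wg a$ for $m=2$.

\begin{cor}\label{inj}
If $\mathrm{BS}(m-1)$ holds, then $\rho_m$ induces an injection
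$$B_m(F)\hookrightarrow CH^m(F,2m-1).$$
\end{cor}

Under the vanishing conjecture this is the injectivity half of
\cite[Conjecture 1.1]{Zh}, with $\cR_m(F)$ as the group of relations.
Three things are not proved here. We do not prove surjectivity. We do not
remove the hypothesis from the last sentence of Theorem~\ref{main}.
Finally, $\cR_m(F)$ contains Goncharov's group of relations, which uses
functional equations of $\Li_m$ alone, but we do not prove the expected
equality of the two groups.

The implication (b)$\Rightarrow$(c) is a version for cycles of the symbol
criterion of Zagier \cite{Za} and Wojtkowiak \cite{W}. The main point of
the paper is (a)$\Rightarrow$(b). We extend the edge homomorphism of
\cite{KRS1} from $K$-theory to its homotopy quotient by the action of line
bundles. In that quotient each single cycle $C_a^{(m)}$ defines a class. We
compute the image of this class by means of the determinant and a
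specialization argument.

\section{The setup}\label{setup}

\noindent{\bf Cycles.} Let $\square=\PP^1\setminus\{1\}$. As in
\cite{BK,GM,Zh}, $C^m(F,n)$ is the group of admissible cycles of
codimension $m$ in $\square^n_F$, made alternating under permutations and
inversions of the coordinates. We give it weight $m$ and degree $2m-n$.
These groups form a commutative differential graded algebra (cdga)
$\cN(F)$, whose cohomology consists of the groups $CH^m(F,n)$ \cite{Lev}.
With $C^{(1)}_a=[1-a]$ one has
\begin{equation}\label{bd}
\pa C_a^{(m)}=\pm\,C_a^{(m-1)}\wg[a].
\end{equation}
Let $\cN'(F)$ be the quotient of $\cN(F)$ by the ideal generated by the
weight one part. The cycles $C_a^{(m)}$ are closed in $\cN'(F)$, and (a)
says that $\rho_m(\xi)=0$ in $H^1\cN'(k)$.

\medskip\noindent{\bf Lie coalgebras.} Let $B=\bigoplus_{r\ge0}B(r)$ be a
cdga graded by weight, with $B(0)=\Q$. We write $QB$ for the complex of
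indecomposables of a free model of $B$. The quadratic part of the
differential makes $\cM(B)=H^1(QB)$ a graded Lie coalgebra. Tensor products
over cdgas are derived. A map $B\to B'$ gives an exact triangle
\begin{equation}\label{tri}
QB\to QB'\to Q(B'\ot_B\Q).
\end{equation}
A positively graded Lie coalgebra has a unique morphism to the cofree Lie
coalgebra on its weight one part that is the identity in weight one. We
call it the \emph{symbol}; it is computed by iterating the cobracket
$\delta$. When the weight one part is a group of functions, the
\emph{reduced symbol} is obtained by taking these functions modulo
constants.

\medskip\noindent{\bf Functional equations.} We recall \cite[\S2]{CMRR}.
Let $L$ be an infinite field. Put $\cA_1(L)=L^\times$, with
$\Cor(x_0,x_1)=x_1-x_0$ for $x_0\ne x_1$. For $m\ge2$ the space $\cA_m(L)$
is generated by elements $\Cor(x_0,\dots,x_m)$, $x_i\in L$, which are
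invariant under cyclic permutations and affine transformations and satisfy
$\Cor(1,0,\dots,0)=0$. In every weight a constant tuple gives zero. The
cobracket is
\begin{equation}\label{cob}
\delta\Cor(x_0,\dots,x_m)=\sum_{j=0}^m\sum_{i=1}^{m-1}
\Cor(x_j,\dots,x_{j+i})\wg\Cor(x_j,x_{j+i+1},\dots,x_{j+m}),
\end{equation}
with indices modulo $m+1$.

Non-constant tuples modulo affine transformations are the points of
$\PP^{m-1}$. A discrete valuation with uniformizer $\pi$ defines a morphism
of Lie coalgebras $\Sp$. It is $u\pi^n\mapsto\bar u$ in weight one, and
reduction of points of $\PP^{m-1}$ in weight $m\ge2$.

Now $\cL_1=\cA_1$, and inductively $\cL_m(L)$ is the quotient of $\cA_m(L)$
by the elements $\Sp_{t\to x}\alpha-\Sp_{t\to y}\alpha$, where
$x,y\in\PP^1(L)$ and $\alpha\in\cA_m(L(t))$ satisfies $\delta\alpha=0$ in
$\bigwedge^2\cL(L(t))$. Then $\cL(L)$ is a Lie coalgebra, and
$\Sp_{t\to x}$ descends to $\cL(L(t))\to\cL(L)$. Put
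$\Li_m(a)=-\Cor(1,0,\dots,0,a)$ and $\Li_m(\infty)=0$. For $a\ne0,1,\infty$
we have $\delta\Li_m(a)=\Li_{m-1}(a)\wg a$.

\medskip\noindent{\bf Motivic cohomology.} We use the following standard
facts; see \cite{CD}, and \cite{Lev}, \cite[\S4]{EL} for the comparison
with cycles. Schemes are localizations of smooth schemes over a field, and
maps of cdgas are understood up to coherent homotopy.

\begin{itemize}
\item[(M1)] The cdgas $\cN(X)=\bigoplus_rR\Gamma(X,\Q(r))$ are
functorial, homotopy invariant and continuous, and have localization
triangles. For a field this is the algebra above. If $\dim X\le1$, the cdga
of cycles in $X\times\square^n$ that are admissible on every fibre maps
naturally to $\cN(X)$.

\item[(M2)] Let $j:Y\to\bar Y$ be the complement of a strict normal
crossing divisor, and let $\pi_1,\dots,\pi_e$ be equations of the branches
through a field-valued point $y$ of $\bar Y$. By purity, the commutative
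algebra of motives $y^*j_*\Q$ is freely generated by the classes
$\pi_i:\Q(-1)[-1]\to y^*j_*\Q$.

\item[(M3)] For a local ring $A$ of such a scheme, the Chern character is a
natural equivalence of commutative algebras between the rational $K$-theory
spectrum $\bK(A)$ and $\bigoplus_r\cN(A)(r)[2r]$.
\end{itemize}

We write $\cM(X)=\cM(\cN(X))$, so that $\cM_1(X)=\cO(X)^\times$. There is
a natural map from $\cM_m(F)$ to the quotient of $C^m(F,2m-1)$ by
boundaries and decomposable cycles.

\medskip\noindent{\bf General linear groups.} For an infinite field $L$,
block sum makes $\bigoplus_{n\ge0}C_*(BGL_n(L))$ a commutative algebra
graded by rank. Apply $Q$, and let $E_n(L)$ be the homology of the rank $n$
part in degree $2n-1$. Then $E(L)=\bigoplus_nE_n(L)$ is a Lie coalgebra,
again by the quadratic part of the differential. We need two results.

\begin{itemize}
\item[(G1)] (\cite{GKR2}; see \cite[\S1.2]{KRS1}.) For $n\ge2$ the rank $n$
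part has no homology in degrees below $2n-1$.

\item[(G2)] (\cite[Theorems C.a, C.b]{KRS1}.) The space $E_n(L)$ has natural
generators $\Cor(x)$, for non-constant $x\in L^{n+1}$. Those with distinct
entries already generate, and their cobracket is \eqref{cob}. The defining
relations are translation invariance, cyclic symmetry, the shuffle
relations in $x_1,\dots,x_n$, and the vanishing of
$$D(x,y)=\Cor(x)-\Cor(y)-\sum\pm\Cor\Bigl(0,
\frac{x_{i_1}-x_{j_1}}{y_{i_1}-y_{j_1}},\dots,
\frac{x_{i_n}-x_{j_n}}{y_{i_n}-y_{j_n}}\Bigr).$$
The sum is over a fixed set of spanning trees on $\{0,\dots,n\}$ with
ordered edges $(i_l,j_l)$. Terms with a zero denominator are omitted.
\end{itemize}

\section{Some lemmas}

From now on $k$ denotes an algebraically closed field and $F_0$ the prime
field.

\begin{lem}\label{free}
{\rm(i)} The graded commutative algebra $\cN(k)$ is free. Hence $\cM_m(k)$
is a subspace of $C^m(k,2m-1)$ modulo boundaries and decomposable cycles.

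{\rm(ii)} If $\mathrm{BS}(m-1)$ holds, then $CH^m(k,2m-1)$ is the kernel of
$\delta$ on $\cM_m(k)$.

{\rm(iii)} If $\mathrm{BS}(m-2)$ holds, then $H^1\cN'(k)(m)\to\cM_m(k)$ is
injective.
\end{lem}

\begin{proof}
(i) Let $Z\subset\square^n$ be irreducible and admissible. Call a set $I$
of coordinates \emph{split} if $Z=Z_I\times Z_{I^c}$. This means that for
$p,q\in Z$, the point $p*_Iq$ with the $I$-coordinates of $p$ and the other
coordinates of $q$ lies in $Z$. Since $p*_{I\cap J}q=(p*_Iq)*_Jq$, the split
sets form a Boolean algebra. So $Z$ is uniquely a product of indecomposable
varieties, and these are admissible. Conversely, a product of irreducible
varieties over $k$ is irreducible.

The class of $Z$ in $\cN(k)$ vanishes exactly when $Z$ has an odd symmetry.
By uniqueness, this happens exactly when a factor has an odd symmetry, or a
factor of odd degree occurs twice up to symmetry. Thus the nonzero classes
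of indecomposable varieties generate $\cN(k)$ freely.

(ii) Filter the decomposable part $D(r)\subset\cN(k)(r)$ by the number of
factors. The graded pieces are $\Sym^j(Q\cN(k))(r)$ for $j\ge2$. Suppose
$H^{\le0}Q\cN(k)$ vanishes in weights less than $r$. Then $H^{\le1}D(r)=0$,
and $H^2D(r)$ embeds in $\bigwedge^2\cM(k)$. Use the long exact sequence of
$D(r)\to\cN(k)(r)\to Q\cN(k)(r)$. By induction it shows that
$\mathrm{BS}(w)$ implies $H^{\le0}Q\cN(k)=0$ in weights at most $w$. For
$r=m$ it then gives (ii).

(iii) Apply the same argument to $\cN'(k)$. Its decomposable part in weight
$m$ involves only generators of weights $2,\dots,m-2$.
\end{proof}

The next lemma is the familiar description of unipotent objects on the
complement of an arrangement. It needs no vanishing hypothesis.

\begin{lem}\label{arr}
Let $Y$ be the complement of finitely many $F$-rational hyperplanes in
$\A^d_F$, and let $V=\cO(Y)^\times/F^\times$.

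{\rm(i)} The kernel of the reduced symbol $\cM(Y)\to\coLie(V)$ is the image
of $\cM(F)$.

{\rm(ii)} If $Y(F)\ne\emptyset$, its image contains every graded Lie
subcoalgebra whose weight two part is spanned by elements $u\wg(1-u)$ with
$u,1-u\in\cO(Y)^\times$.
\end{lem}

\begin{proof}
Put $\Phi=\cN(Y)\ot_{\cN(F)}\Q$. Remove the hyperplanes one at a time. The
localization triangles and induction show that $\Phi(r)$ has cohomology
only in degree $r$, and that $H^1\Phi=V$. The subalgebra
$\bigoplus_r\tau^{\le r}\Phi(r)$ maps quasi-isomorphically to both $\Phi$
and $H=H^*\Phi$. So $Q\Phi$ is the Harrison complex of $H$, which starts in
degree one with $\coLie(V)$. It follows that $\cM(\Phi)\subset\coLie(V)$ is
the graded dual of the Lie algebra with generators $V^*$ and relations the
image of $(H^2)^*\to\bigwedge^2V^*$.

Now (i) follows from \eqref{tri}. A rational point splits \eqref{tri}, so
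that $\cM(Y)\to\cM(\Phi)$ is onto. Since $u\wg(1-u)$ maps to zero in $H^2$,
we get (ii).
\end{proof}

By continuity, (i) also holds for $\cM(k(t))$ over $k$. Degenerate
arguments are handled by the following form of Deligne's tangential base
points.

\begin{lem}\label{val}
Let $Y\subset\bar Y$ be as in {\rm(M2)} and let $m\ge2$. Each
$\phi\in\cM_m(Y)$ has a value $\phi(y)\in\cM_m(L)$ at every field-valued
point $y\in\bar Y(L)$. It is natural in $L$, and it is the usual pull-back
if $y\in Y(L)$ or if $\phi$ comes from $\bar Y$.

Let $\cO$ be a discrete valuation ring with fraction field $K$, residue
field $L$ and uniformizer $\pi$. Write $\spc:\cM_m(K)\to\cM_m(L)$ for the
value at the closed point.

{\rm(i)} The maps $\spc$, together with $u\pi^n\mapsto\bar u+n\pi$ in weight
one, form a morphism of Lie coalgebras $\cM(K)\to\cM(L)\oplus\Q\pi$.

{\rm(ii)} If $g\in\bar Y(\cO)$ restricts to $g_K$ and $g_L$, then
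$\spc\phi(g_K)=\phi(g_L)$.
\end{lem}

\begin{proof}
By (M2), the cochain algebra of $y^*j_*\Q$ is
$\cN_y=\cN(L)\ot\bigwedge(\pi_1,\dots,\pi_e)$. Hence
$\cM(\cN_y)=\cM(L)\oplus\bigoplus_i\Q\pi_i$, with the $\pi_i$ in weight
one. Define $\phi(y)$ by $\cM_m(Y)\to\cM_m(\cN_y)\cong\cM_m(L)$. This gives
everything except (ii).

The last isomorphism is inverse to the one induced by the unit, so it is
induced by any augmentation $y^*j_*\Q\to\Q$. Let $j'$ and $i$ be the
inclusions of the generic and closed points of $\operatorname{Spec}\cO$. An
augmentation of $g_K^*j_*\Q$ is adjoint to a map of algebras
$g^*j_*\Q\to j'_*\Q$. Apply $i^*$ and compose with an augmentation of
$i^*j'_*\Q$. The result is an augmentation of $g_L^*j_*\Q$, which proves
(ii).
\end{proof}

\begin{lem}\label{formal}
{\rm(i)} An element of $\cL_m(k(t))$ with zero reduced symbol lies in
$\cL_m(k)$.

{\rm(ii)} For any field $L\supset k$, the map $\cL(k)\to\cL(L)$ is
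injective.
\end{lem}

\begin{proof}
(ii) By induction on the weight, the vanishing of an element of $\cL(L)$
is witnessed by finitely many elements of $L$ satisfying finitely many
polynomial equations and inequations. These elements are the coefficients
of the rational functions that occur. By the Nullstellensatz the same
system has a solution in $k$.

(i) The case $m=1$ is clear, and we use induction. Write
$\cL(k(t))=\cL(k)\oplus P$ with $P=\ker\Sp_{t\to\infty}$. In weights less
than $m$, the quotient Lie coalgebra $P$ embeds in
$\coLie(k(t)^\times/k^\times)$. Let $\alpha\in P_m$ have zero reduced
symbol. Then $\delta\alpha$ has no component in $\bigwedge^2\cL(k)$ or in
$\bigwedge^2P$. So $\delta\alpha=\sum c_i\wg q_i$, with $q_i\in P$ and
linearly independent $c_i\in\cL(k)$.

The component of $\delta\delta\alpha=0$ in $\cL(k)\ot\bigwedge^2P$ shows
that each $q_i$ has zero cobracket in $P$, and hence has weight one. Thus
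$$\delta\alpha=\sum_{a\in k}c_a\wg(t-a),\qquad c_a\in\cL_{m-1}(k).$$
Adjoin a variable $z$ and specialize at $t=a$, once with the uniformizer
$t-a$ and once with $(t-a)/z$. The two specializations agree on $\alpha$,
so $c_a\wg z=0$ and $c_a=0$. Therefore $\delta\alpha=0$. Now apply the
definition of $\cL_m(k(t))$ to $\alpha(s)$, at $s=t$ and $s=\infty$. It
gives $\alpha=0$.
\end{proof}

An element of $\Q[\PP^1_{F(t)}]$ killed by Goncharov's differential has
zero symbol. So (i) shows that $\cR_m(F)$ contains his group of relations.

The cycle $C_1^{(m)}$ needs one explicit computation.

\begin{lem}\label{one}
Over $F_0$, modulo boundaries and negligible cycles,
$$C_1^{(m)}\equiv2^{m-1}\bigl(C_1^{(m)}+C_{-1}^{(m)}\bigr).$$
\end{lem}

\begin{proof}
Both cycles are closed, because $[\pm1]=0$. Over a finite field they are
therefore boundaries. So let $F_0=\Q$.

Let $a=\pm1$. On $T=\Gm^{m-1}$, with coordinates $x_1,\dots,x_{m-1}$, put
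$x_0=1$, $x_m=a$ and $y_j=x_j/x_{j-1}$ for $1\le j\le m$. Let $\Theta$ be a
cycle in $T\times\square^n$ that is admissible on every fibre. Let
$\psi_j\subset\A^1\times\square^{n_j}$ be divisors that are empty over $0$
and admissible on each fibre outside a finite set $S$. Write
$\langle\Theta;\psi_1,\dots,\psi_m\rangle_a$ for the direct image along $T$
of $\Theta\wg\psi_1(y_1)\wg\dots\wg\psi_m(y_m)$. We shorten this to
$\langle\Theta;\psi\rangle_a$ if all $\psi_j$ equal $\psi$.

The projection is proper on the support, since some $y_j$ tends to $0$ at
infinity of $T$. Where exactly $r$ of the $y_j$ lie in $S$, the fibres meet
the faces with excess at most $r$. This locus has codimension at least $r$
if $r<m$. So the direct image is admissible, and its boundary is given by
the Leibniz rule, provided $\Theta$ is empty where all $y_j$ lie in $S$.

Put $\Theta_1=[x_1,\dots,x_{m-1}]$ and $\Theta_2=[x_1^2,\dots,x_{m-1}^2]$.
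Then $C_a^{(m)}=\langle\Theta_1;[1-y]\rangle_a$. Squaring on $T$ has degree
$2^{m-1}$, so $2^{m-1}C_1^{(m)}=\langle\Theta_2;[1-y^2]\rangle_1$. We use
the usual curves
$$H(g,h)=\Bigl[z,\frac{(z-g)(z-h)}{(z-1)(z-gh)}\Bigr],\qquad
\pa H(g,h)=\pm([g]+[h]-[gh]).$$
The divisor $H(1-y,1+y)$ satisfies our conditions with $S=\{\pm1\}$, and
its extra face over $S$ is degenerate. The cycle $\Theta_2$ is empty where
$y_1=\pm1$, and restricts to zero on each divisor $y_j=\pm1$. Modulo
boundaries we may thus replace the factors $[1-y_j^2]$, one at a time, by
$[1-y_j]+[1+y_j]$. Change the signs of the $x_j$ in each of the resulting
$2^m$ terms. This gives
$$C_1^{(m)}\equiv\langle\Theta_2;[1-y]\rangle_1+
\langle\Theta_2;[1-y]\rangle_{-1}.$$

A telescoping sum with the curves $H(x_i,x_i)$ gives a cycle $\Theta$ with
$\pa\Theta=\Theta_2-2^{m-1}\Theta_1$, which is empty where some $x_i=1$.
Antisymmetrize it in $x_1,\dots,x_{m-1}$; this does not change $\pa\Theta$.
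Then $\langle\Theta;[1-y]\rangle_a$ is admissible, with $S=\{1\}$. The
cycle $\Theta$ restricts to zero on $y_j=1$ unless $j=m$ and $a=-1$. In
that case $x_{m-1}$ is constant, and the boundary term is negligible. Hence
$\langle\Theta_2;[1-y]\rangle_a\equiv2^{m-1}C_a^{(m)}$.
\end{proof}

The last lemma carries results about fields over to a local ring. It is a
variant of the usual general position argument.

\begin{lem}\label{sub}
Let $k$ be uncountable and let $\cO=k[t]_{(t-a)}$. Let $I$ be the poset of
countable subfields of $\cO$ of infinite transcendence degree over $F_0$.
For any finite product $G$ of general linear groups,
$$\hocolim_{L\in I}C_*(BG(L))\simeq C_*(BG(\cO)).$$
\end{lem}

\begin{proof}
Let $A$ be $\cO$ or a member of $I$. Call $(g_0,\dots,g_p)\in G(A)^{p+1}$
generic if the residues of the entries of $g_0^{-1}g_1,\dots,g_0^{-1}g_p$
are algebraically independent over $F_0$. Faces of generic tuples are
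generic, and any finite set of generic tuples can be coned off by a
sufficiently general element of $G(A)$. So these tuples span a free
resolution of $\Q$. Thus $C_*(BG(A))$ is naturally equivalent to a complex
whose basis in degree $p$ is the set of ring maps
$\varphi:F_0(G^p)\to A$.

It now suffices to show, for each $\varphi:F_0(G^p)\to\cO$ with image
$L_0$, that the poset $\{L\in I:L\supset L_0\}$ is contractible. Given
finitely many of its members, choose $u=(u_1,u_2,\dots)$ in $k$,
algebraically independent over the compositum of their images and that of
$L_0$ in the residue field. For each of these members $L$ we have
$L(u)\subset\cO$. The inclusions $L\subset L(u)\supset L_0(u)$ contract the
given finite subposet inside the whole one.
\end{proof}

\section{Goncharov's relations in all weights}

\begin{thm}\label{direct}
Let $m\ge2$.

{\rm(i)} Let $F$ be any field. Let $f_i\in F(t)$ be non-constant functions
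such that all zeros and poles of $f_i$ and $1-f_i$ are $F$-rational.
Suppose that
\begin{equation}\label{crit}
\sum_in_i\,\bigl((1-f_i)\wg f_i\bigr)\ot f_i^{\ot(m-2)}=0,
\end{equation}
where functions are taken modulo $F^\times$. Then, modulo boundaries and
decomposable cycles over $F$, the cycle $\sum n_i\rho_m\{f_i(x)\}$ does not
depend on $x\in\PP^1(F)$.

{\rm(ii)} There is a linear map $\cL_m(k)\to\cM_m(k)$ that sends $\Li_m(a)$
to the class of $\rho_m\{a\}$ for every $a\in\PP^1(k)$.
\end{thm}

\begin{proof}
{\bf Step} (1). The polylogarithm in $\cM$.

\medskip
Let $\cP$ be the free cdga on generators $\lambda,p_1,p_2,\dots$ of degree
one and weights $1,1,2,\dots$, with $d\lambda=dp_1=0$ and
$dp_r=p_{r-1}\lambda$. Put $U=\PP^1_{F_0}\setminus\{0,1,\infty\}$. By
\eqref{bd} and (M1) there are signs $\eps_r$, with $\eps_1=-1$, such that
\begin{equation}\label{P}
\cP\to\cN(U),\qquad\lambda\mapsto[t],\quad p_r\mapsto\eps_rC_t^{(r)}
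\end{equation}
is a map of cdgas. Let $\ell_r\in\cM_r(U)$ be the class of $p_r$. Then
$\delta\ell_r=\ell_{r-1}\wg t$, so $\ell_m$ has the same symbol as
$\Li_m(t)$.

Condition \eqref{crit} says that $\sum n_if_i^*\ell_m$ has zero reduced
symbol. By Lemma~\ref{arr}(i) this element comes from $\cM_m(F)$.
Lemma~\ref{val}(ii) then shows that
\begin{equation}\label{const}
\sum_in_i\,\ell_m(f_i(x))\quad\text{does not depend on }x\in\PP^1(F).
\end{equation}

\medskip\noindent
{\bf Step} (2). The values at $0$, $1$ and $\infty$.

\medskip
We claim that $\ell_m(a)$ maps to the class of $\eps_m\rho_m\{a\}$ for all
$a\in\PP^1(F)$. Together with \eqref{const} this proves (i). For
$a\ne0,1,\infty$ the claim follows from \eqref{P}.

Apply Lemma~\ref{val}(i) at $t=0$ to $\delta\ell_{m+1}=\ell_m\wg t$. The
left side goes into $\bigwedge^2\cM(F_0)$, and the right side goes to
$\ell_m(0)\wg\pi$. Hence $\ell_m(0)=0$. In the same way $\ell_m(\infty)=0$.

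If $F_0$ is finite, then $\cM(F_0)=0$ and $C_1^{(m)}$ is a boundary. If
$F_0=\Q$, apply \eqref{const} to $\{t^2\}-2^{m-1}(\{t\}+\{-t\})$ at $0$ and
$1$. We get $\ell_m(1)=2^{m-1}(\ell_m(1)+\ell_m(-1))$. Comparison with
Lemma~\ref{one} proves the claim for $a=1$.

\medskip\noindent
{\bf Step} (3). Correlators.

\medskip
Work over $k$. Let $Y=M_{0,m+2}$ be the space of tuples
$(x_0,\dots,x_m)$ with distinct entries and $x_0=0$, $x_1=1$. Let
$\bar Y=\overline M_{0,m+2}$. Contracting the components that do not carry
the marked point $\infty$ gives Kapranov's morphism
$\kappa:\bar Y\to\PP^{m-1}$. Its fibres are products of spaces
$\overline M_{0,j}$. So $\kappa$ is onto on points over any infinite field,
and its fibres over $k$ are connected by chains of rational curves.

The correlators of subtuples of $(x_0,\dots,x_m)$ span a Lie coalgebra. In
weight two their cobrackets have the form $\pm u\wg(1-u)$. By
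Lemma~\ref{arr}(ii) there is $\phi\in\cM_m(Y)$ with the same reduced symbol
as $\Cor(x_0,\dots,x_m)$.

For every $y\in\bar Y(k(t))$, the elements $\phi(y)$ and $\Cor(\kappa y)$
have the same reduced symbol. To see this, take a smooth curve in
$\bar Y_{k(t)}$ that passes through $y$ and meets $Y$. The two symbols agree
modulo $k^\times$ at its generic point. By Lemma~\ref{val}, $\spc$ and
$\Sp$ extend to morphisms of Lie coalgebras that agree in weight one, and
they carry these elements to $\phi(y)$ and $\Cor(\kappa y)$.

As in Step (1), we conclude the following.
\begin{itemize}
\item[($*$)] If $y_i\in\bar Y(k(t))$ and $\sum n_i\Cor(\kappa y_i)$ has zero
reduced symbol, then $\sum n_i\phi(y_i(x))$ does not depend on
$x\in\PP^1(k)$.
\end{itemize}

\medskip\noindent
{\bf Step} (4). Proof of (ii).

\medskip
Apply ($*$) to rational curves in the fibres of $\kappa$. It shows that
$\phi$ descends to a function $\PP^{m-1}(k)\to\cM_m(k)$. Subtract a
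constant so that $\phi(1,0,\dots,0)=0$.

Lift $(1,0,\dots,0,t)$ to $y\in\bar Y(k(t))$. Then $\phi(y)+\ell_m(t)$ has
zero reduced symbol and vanishes at $t=0$. Hence
$\phi(1,0,\dots,0,a)=-\ell_m(a)$ for all $a$, and $a=\infty$ gives
$\phi(0,\dots,0,1)=0$. By ($*$) applied to lines, the difference
$\phi(x_0,\dots,x_m)-\phi(x_1,\dots,x_m,x_0)$ is constant. It vanishes at
$(1,0,\dots,0)$, so it is zero.

Thus $\phi$ defines a linear map on $\cA_m(k)$. By ($*$) it kills the
relations that define $\cL_m(k)$. By Step (2), $\eps_m\phi$ is the required
map.
\end{proof}

Put $T(a)=\{a\}+\{1-a\}+\{1-a^{-1}\}$. Let $R(a,b,c)$ be Goncharov's
22-term expression, as written in \cite[\S1]{Zh} with the terms $\{1\}$.

\begin{cor}\label{wt3}
Let $F$ be any field, $a,b\in F^\times$ and $c\in\PP^1(F)$. Modulo
boundaries and negligible cycles over $F$, the map $\rho_3$ kills
$$\{a\}-\{a^{-1}\},\qquad T(a)-\{1\},\qquad R(a,b,c).$$
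The arguments of $R$ are evaluated as rational functions of $c$, and may
equal $0$, $1$ or $\infty$.
\end{cor}

\begin{proof}
The expressions $\{t\}-\{t^{-1}\}$, $T(t)$ and $R(a,b,t)$ are killed by
Goncharov's differential \cite{Go}, so their non-constant terms satisfy
\eqref{crit}. The only argument whose degree can exceed one is
$$f=\frac{bt-t+1}{bt(ta-a+1)},\qquad\text{for which}\qquad
1-f=\frac{(t-1)(1+abt)}{bt(ta-a+1)}.$$
So Theorem~\ref{direct}(i) applies, and we may set $t=0$. This proves the
first two relations. Modulo inversion, $\{0\}$ and $\{\infty\}$, the value
of $R(a,b,t)$ at $t=0$ is $T(a)+T(ab-b+1)-2\{1\}$. This proves the third.
\end{proof}

\section{Completeness of the relations}

\begin{thm}\label{converse}
For every algebraically closed field $k$ and every $m\ge2$ there is a
linear map
$$\sigma_m:H^1\cN'(k)(m)\to\cL_m(k)$$
such that $\sigma_m(C_a^{(m)})=\Li_m(a)$ for all $a\in k^\times$.
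\end{thm}

\begin{proof}
We use homological degrees, so that $C^r(k,n)$ has degree $n$. The letter
$A$ stands for an infinite field or a ring $k[t]_{(t-a)}$.

\medskip\noindent
{\bf Step} (1). The edge homomorphism modulo line bundles.

\medskip
Let $\cC$ be a symmetric monoidal groupoid with an additive rank function,
trivial in rank zero. Segal's spectrum $\bK(\cC)$ is built from the
groupoids of tuples of objects of $\cC$. Following Rognes \cite{Ro}, let
$F_n\bK(\cC)$ be the part built from tuples of total rank at most $n$. The
quotient $\gr_n=F_n/F_{n-1}$ is the rank $n$ part of the infinitely
iterated bar construction of $C_*(B\cC)$. So it is the rank $n$ part of
$QC_*(B\cC)$ \cite[\S13]{GKR1}.

For the groupoid of free $A$-modules of finite rank we obtain $\bK(A)$.
Tensoring with a module of rank one preserves rank. Hence the $F_n\bK(A)$
are modules over $\Lambda=C_*(BA^\times)\simeq\Sym(A^\times[1])$. Put
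$$\oK(A)=\bK(A)\ot_\Lambda\Q,\qquad\bW(A)=\bK(A)/F_{m-1}\bK(A).$$
Suppose that $\bW(A)$ has no homology below degree $2m-1$. Then
$H_{2m-1}(\bW(A)\ot_\Lambda\Q)=H_{2m-1}\bW(A)$, and we get a natural map
$$s:H_{2m-1}\oK(A)\to H_{2m-1}\bW(A).$$
By (G1) this applies to a field $L$, and then $H_{2m-1}\bW(L)=E_m(L)$.

It also applies to $\cO=k[t]_{(t-a)}$ if $k$ is uncountable. Indeed, the
functor $\bW$ is built by homotopy colimits and shifts from the functors
$C_*(BG(-))$ of Lemma~\ref{sub}. So $\bW(\cO)=\hocolim_I\bW(L)$. This also
shows that
\begin{equation}\label{gen}
H_{2m-1}\bW(\cO)\text{ is spanned by the images of the }E_m(L),\ L\in I.
\end{equation}

\medskip\noindent
{\bf Step} (2). The class of a single cycle.

\medskip
The map of commutative algebras $\Lambda\to\bK(A)$ is bijective on $H_0$
and $H_1$. It is onto on $H_2$, since $K_2(A)$ is generated by symbols.
Hence $\oK(A)$ is a commutative algebra with $H_1=H_2=0$. Consider a map to
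$\oK(A)$ from a complex with homology only in degree one. It is
null-homotopic, and the null-homotopy is unique up to homotopy.

We use this twice, together with (M3). First, Lemma~\ref{free}(i) gives
$\cN'(k)=\cN(k)\ot_{\Sym\cN(k)(1)}\Q$. So $\cN(k)\to\oK(k)$ factors
canonically through $\cN'(k)$.

Second, for $a\in U(A)$ the map $\cP\to\cN(A)\to\oK(A)$ given by \eqref{P}
factors canonically through $\cP/(\lambda)$. The element $p_m$ is closed in
$\cP/(\lambda)$, and so defines
$$\pol(a)\in H_{2m-1}\oK(A).$$
By uniqueness of the null-homotopies, $\pol(a)$ is natural in $A$. For the
same reason, when $A=k$ it is the image of $\eps_mC_a^{(m)}\in\cN'(k)$.

\medskip\noindent
{\bf Step} (3). The symbol of $s(\pol(a))$.

\medskip\noindent
{\bf Claim.} There is $c\in\Q^\times$ such that, for every infinite field
$L$ over $F_0$ and every $a\in U(L)$, the symbol of $s(\pol(a))\in E_m(L)$
is $c$ times the symbol of $\Li_m(a)$.

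\medskip
For a $\Q$-vector space $V$, let $\cC_V$ be the groupoid with objects
$0,1,2,\dots$, where each $n\ge1$ has automorphism group $V$ and $0$ has
trivial automorphism group. Addition makes it symmetric monoidal. Let $BV$
act on it so that $v$ gives the automorphism $nv$ of the object $n$. For
$V=L^\times\ot\Q$, rank and determinant define an equivariant symmetric
monoidal functor from vector spaces over $L$ to $\cC_V$. We carry out Step
(1) for $\cC_V$, with $\Lambda=\Sym(V[1])$.

We have $C_*(B\cC_V)\simeq\Q\oplus(z\Q[z]\ot\Lambda)$, where $z$ has rank
one and degree zero. This algebra is a free $\Q[z]$-module. Its quotient by
$z$ is $\Q\oplus z\Lambda^+$, with zero multiplication on $z\Lambda^+$. By
\eqref{tri},
\begin{equation}\label{gr}
\gr_1=\Lambda,\qquad\gr_n=\coLie_n(\Lambda^+[1])[-1]\quad(n\ge2).
\end{equation}
So the analogue of (G1) holds, and the groups $H_{2n-1}(\gr_n)$ form the
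cofree Lie coalgebra $\coLie(V)$. The determinant therefore induces the
symbol map on $E(L)$. We get a commutative square
$$\begin{array}{ccc}
H_{2m-1}\oK(L)&\overset{s}{\longrightarrow}&E_m(L)\\
\downarrow&&\downarrow\\
H_{2m-1}\oK_V&\overset{\theta}{\longrightarrow}&\coLie_m(V),
\end{array}$$
where $\oK_V=\bK(\cC_V)\ot_\Lambda\Q$ and $\theta$ is natural in $V$.

The group completion of $B\cC_V$ is $\mathbb Z\times BV$. Hence
$\bK(\cC_V)=\tau_{\le1}\Lambda$, and the determinant is the truncation map
$\bK(L)\to\tau_{\le1}\bK(L)=\tau_{\le1}\Lambda$, which is a map of
$\Lambda$-algebras. Thus $\oK_V$ is the Koszul complex
$(\Q\oplus V[1])\ot\Sym(V[2])$, and
$$H_{2m-1}\oK_V=(V\ot\Sym^{m-1}V)/\Sym^mV .$$
Resolve $\cP/(\lambda)$ by $\cP[\mu]$ with $d\mu=\lambda$. The class of
$p_m$ is represented by $\sum_{j<m}\pm\,p_{m-j}\mu^j/j!$. Truncation kills
$p_r$ for $r\ge2$. So $\pol(a)$ maps to $\pm\,w\ot v^{m-1}/(m-1)!$, where
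$v$ and $w$ are the classes of $a$ and $1-a$ in $V$.

We show next that $\theta$ is injective. The quotient $\gr_n$ is built from
the spaces $B(V^j)$, indexed by tuples of positive ranks with
$n_1+\dots+n_j=n$. For each of them,
$$V^j=\{(n_1v,\dots,n_jv):v\in V\}\oplus\ker(\text{sum}:V^j\to V),$$
and these decompositions are compatible with the structure maps. Hence
$\gr_n\simeq\Lambda\ot X_n$ as a $\Lambda$-module, naturally in $V$, where
$X_n=\gr_n\ot_\Lambda\Q$. In particular $H_{2m-1}(X_n)$ is a subfunctor of
$H_{2m-1}(\gr_n)$. By \eqref{gr} the latter is homogeneous of degree $2m-n$
in $V$.

Consider the endomorphism $2\cdot\mathrm{id}_V$. On
$H_{2m-1}(F_{m-1}\bK(\cC_V)\ot_\Lambda\Q)$ it is annihilated by a
polynomial whose roots are the numbers $2^{2m-n}$ with $n<m$. On
$H_{2m-1}\oK_V$ it acts by $2^m$. So the map from the first group to the
second is zero, and $\theta$ is injective.

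Finally, take $V$ with basis $v,w$. By naturality, $\theta(w\ot v^{m-1})$
lies in the part of $\coLie_m(V)$ of bidegree $(m-1,1)$, and it is nonzero.
That part is a line, spanned by the universal expression for the symbol of
$\Li_m$. Naturality in $V$ now proves the claim.

\medskip\noindent
{\bf Step} (4). From $E_m(k)$ to $\cL_m(k)$.

\medskip
We check that $\Cor(x)\mapsto\Cor(x)$ defines a map
$r:E_m(k)\to\cL_m(k)$; compare the realization maps of \cite{KRS1}.

Regard $D(x,y)$ as an element of $\cA_m$. If the entries of $x$ and $y$ are
independent variables, all its tuples have distinct entries, so its symbol
is zero by (G2). By specialization, the symbol is zero whenever $x$ is
non-constant and the $y_i$ are distinct.

Now let $y\in k^{m+1}$ be non-constant and let $x$ be generic. The
specialization of $D(x,y+ux)$ at $u=0$ differs from $D(x,y)$ by correlators
with entries $0$ and $1$, and these have zero symbol. So $D(x,y)$ has zero
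symbol for generic $x$, and hence for all non-constant $x$. Apply
Lemma~\ref{formal}(i) along the line from $x\in k^{m+1}$ to $y$. It gives
$D(x,y)=D(y,y)=0$ in $\cL_m(k)$, since $\Cor(0,1,\dots,1)=0$.

In the same way, a shuffle sum has zero symbol, so it equals its value at
$(1,0,\dots,0)$, which is zero. The remaining relations hold in $\cA_m(k)$.

We define $\sigma_m$ to be $\eps_mc^{-1}\,r\circ s$, composed with the map
induced by $\cN'(k)\to\oK(k)$. It is natural in $k$.

\medskip\noindent
{\bf Step} (5). Specialization.

\medskip
By Lemma~\ref{formal}(ii) we may enlarge $k$ and assume that it is
uncountable. Let $a\in U(k)$ and $\cO=k[t]_{(t-a)}$. By \eqref{gen} and
(G2), the class $s(\pol(t))\in H_{2m-1}\bW(\cO)$ is represented by a
combination $\alpha$ of correlators, each of which has distinct entries in
some subfield of $\cO$.

Regard $\alpha$ as an element of $\cL_m(k(t))$. By Step (3) and
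Lemma~\ref{formal}(i),
$$\alpha=c\Li_m(t)+\gamma,\qquad\gamma\in\cL_m(k).$$
Over an algebraic closure of $k(t)$, the element $\alpha$ becomes
$rs(\pol(t))$, which does not involve $a$. By Lemma~\ref{formal}(ii),
$\gamma$ is therefore independent of $a$.

The valuation is trivial on every subfield of $\cO$. So
$\Sp_{t\to a}\alpha$ is obtained by mapping the entries of $\alpha$ to the
residue field. By naturality of $s$ and $\pol$ for $\cO\to k$, it equals
$rs(\pol(a))$. Thus
\begin{equation}\label{almost}
rs(\pol(a))=c\Li_m(a)+\gamma\qquad\text{for all }a\in U(k).
\end{equation}

\medskip\noindent
{\bf Step} (6). The constant.

\medskip
Choose $N\ge2$ invertible in $k$, and $b\in\bar F_0$ with $b^N\ne0,1$. Put
$$\xi_0=\{b^N\}-N^{m-1}\sum_{\zeta^N=1}\{\zeta b\}.$$
As a function of $b$ this has zero symbol, and it vanishes in $\cL_m$ at
$b=0$. So $\xi_0\in\cR_m(\bar F_0)$ by Lemma~\ref{formal}(i). The vanishing
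conjecture holds for $\bar F_0$, by the theorems of Borel and Quillen.
Hence Theorem~\ref{direct}(ii) and Lemma~\ref{free}(iii) show that
$\rho_m(\xi_0)$ is a boundary in $\cN'(\bar F_0)$. Now \eqref{almost} gives
$(1-N^m)\gamma=0$, so $\gamma=0$.

This proves $\sigma_m(C_a^{(m)})=\Li_m(a)$ for $a\ne1$. The case $a=1$
follows from Lemma~\ref{one}, because
$\Li_m(1)=2^{m-1}(\Li_m(1)+\Li_m(-1))$ by Lemma~\ref{formal}(i). In
characteristic two these identities say that both sides are zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} and Corollary~\ref{inj}]
Theorem~\ref{converse} gives (a)$\Rightarrow$(b), and
Theorem~\ref{direct}(ii) gives (b)$\Rightarrow$(c). Under
$\mathrm{BS}(m-2)$, Lemma~\ref{free}(iii) gives (c)$\Rightarrow$(a).

Assume $\mathrm{BS}(m-1)$. Then $\{a\}\mapsto\ell_m(a)$ embeds
$\Q[\PP^1_F]/\cR_m(F)$ in $\cM_m(k)$. Since
$\delta\ell_m(a)=\ell_{m-1}(a)\wg a$, it maps $B_m(F)$ into $\ker\delta$,
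which is $CH^m(k,2m-1)$ by Lemma~\ref{free}(ii). The image is fixed by
$\operatorname{Aut}(k/F)$. With rational coefficients the fixed subspace is
$CH^m(F,2m-1)$.
\end{proof}

\end{document}
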